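\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{indentfirst}

\title{On periodic subgroups and definable amenability in ordered and $p$-adic NIP theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{Conj}{Conjecture}

\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PSL}{\mathrm{PSL}}
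\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\dfg}{\mathrm{dfg}}
\newcommand{\fsg}{\mathrm{fsg}}
\newcommand{\NIP}{\mathrm{NIP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sq}{\subseteq}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a group definable in an arbitrary $\NIP$ expansion of a linear order or of a $p$-adically closed field. We prove that the theorems of Jordan, Schur and Burnside on complex linear groups hold for $G$: there is an $N$ such that every periodic subgroup of $G$ embeds in the unitary group $\U(N)$. In particular, every infinite subgroup of $G$ has an infinite abelian subgroup. If $G$ is definably amenable, we show that it is an extension of a compact Lie group by a type-definable torsion-free group. No dimension theory, distality or rank assumption is needed.
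\end{abstract}

\section{Introduction}

Groups definable in $o$-minimal structures and in $p$-adically closed fields resemble Lie groups. One aim of definable topological dynamics is to explain how much of this resemblance is due to $\NIP$ alone. The general theory \cite{HPP,CS} supplies generic types, invariant measures and the compact group $G/G^{00}$. It says much less about $G$ as an abstract group, for instance about its torsion.

The setting of Yao and Zhang \cite{YZ} shows what one would like to have. They study the minimal flows of a group $G$ with a definable exact sequence
\begin{equation}\label{eq-decomp}
1\rightarrow H\rightarrow G\rightarrow C\rightarrow 1,
\end{equation}
in which $H$ has definable $f$-generics ($\dfg$) and $C$ has finitely satisfiable generics ($\fsg$). In an $o$-minimal expansion of a real closed field, every definably amenable group has such a sequence, with $H$ torsion-free and $C$ definably compact \cite{CP}. Moreover $C^{00}$ is torsion-free and $C/C^{00}$ is a compact Lie group \cite{HPP,Ber}. Thus a single compact Lie group accounts for all the torsion of $G$. Decompositions as in (\ref{eq-decomp}) have recently been obtained over $p$-adically closed fields \cite{PYZ,Zh-unif}, and over $P$-minimal fields with definable Skolem functions \cite{Pmin}.

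These results rely on the geometry of the ambient structure. So do Strzebonski's theorem that $o$-minimal groups of finite exponent are finite \cite{Str}, the count of torsion points by Edmundo and Otero \cite{EO}, and Spink's theorem on the absence of small torsion \cite{Spink}. The closest earlier result we know that uses only $\NIP$ and an order is due to Shelah and Simon \cite[Theorem 2.1]{ShS}: a linearly ordered $\NIP$ structure defines no infinite vector space over $\mathbb F_p$. Their proof uses the Ramsey theorem for affine spaces.

In this paper $T$ is a complete one-sorted $\NIP$ theory which satisfies one of the following:
\begin{itemize}
\item[(O)] $T$ expands the theory of a linear order;
\item[(P)] $T$ expands the theory of the field $\Q_p$.
\end{itemize}
Examples are weakly $o$-minimal theories, real closed valued fields, dense pairs of real closed fields, the differential field of transseries, $P$-minimal fields, and the Shelah expansions of all of these. Definable groups live in a power of the home sort, but their subgroups are arbitrary and need not be definable. A group is \emph{periodic} if all its elements have finite order.

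\begin{theorem}\label{main-JS}
Assume (O) or (P), and let $G$ be a definable group. There is an $N$ such that every periodic subgroup of $G$ embeds in $\U(N)$. It depends on the formulas defining $G$, but not on their parameters. Consequently:
\begin{enumerate}
\item (Jordan--Schur) Every periodic subgroup of $G$ has an abelian normal subgroup which embeds in $(\Q/\Z)^N$ and whose index is bounded in terms of $N$.
\item (Burnside--Schur) A subgroup of $G$ is finite if it has finite exponent, or if it is periodic and finitely generated.
\item Every infinite subgroup of $G$ has an infinite abelian subgroup.
\end{enumerate}
\end{theorem}

Since $\U(N)$ is definable in the real field, this determines exactly which periodic groups occur in groups definable in ordered $\NIP$ structures: they are the periodic complex linear groups.

Our second result extends the $o$-minimal description of definably amenable groups recalled above. A group is \emph{bi-orderable} if it has a linear order invariant under left and right multiplication.

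\begin{theorem}\label{main-decomp}
Let $G$ and $N$ be as in Theorem \ref{main-JS}, and suppose that $G$ is definably amenable.
\begin{enumerate}
\item There is a type-definable torsion-free normal subgroup $H\supseteq G^{00}$ such that $G/H$, with the logic topology, is isomorphic to a closed subgroup of $\U(N)$.
\item If $G$ has $\dfg$, then $H$ is definable and has finite index.
\item Under (O), the group $G^{00}$ is bi-orderable.
\end{enumerate}
\end{theorem}

Theorem \ref{main-JS} makes no amenability assumption. We deduce it from the following alternative.

\begin{theorem}\label{main-alt}
Let $G$ and $N$ be as in Theorem \ref{main-JS}, and let $\Gamma\leq G$ have no non-abelian free subgroup.
\begin{enumerate}
\item There is a homomorphism $\Gamma\rightarrow \U(N)$ with torsion-free kernel and virtually abelian image.
\item Under (O), if $\Gamma$ is infinite and finitely generated, then it has finite quotients of arbitrarily large order.
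\end{enumerate}
\end{theorem}

The proof has two steps. First we need a $\Gamma$-invariant Keisler measure. Periodic groups need not be amenable, so this takes some work. We follow the boundary and ping-pong strategy of Furstenberg, Tits \cite{Tits} and Margulis \cite{Mar}. The contraction needed for ping-pong comes from a maximality argument of the kind used for dp-rank \cite[Chapter 4]{Sim-Book}. VC-approximation of measures was applied to proximal definable flows by Zhang \cite{Zh-prox}.

Next, an invariant measure gives finite-dimensional representations which approximate any given definable family. This mechanism is familiar from tame dynamics \cite{Gl-tame} and from arithmetic regularity for sets of finite VC-dimension \cite{CPT}. The main point is that an order, or a $p$-adic valuation, breaks the symmetry of a finite cyclic group by an amount which is \emph{independent of the size of that group}. Hence one representation detects all the torsion.

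\subsection{Notation and conventions}

We work in a monster model $\M$ of $T$ and identify definable sets with their $\M$-points. Parameters are allowed. We write $S_G(\M)$ for the space of global types on $G$, and $\Stab(q)$ for the left stabilizer of $q\in S_G(\M)$. A \emph{measure on $G$} is a global Keisler measure, that is, a finitely additive probability measure on the definable subsets of $G$. We also regard it as a regular Borel measure on $S_G(\M)$. The group acts on measures by $(g\mu)(X)=\mu(g^{-1}X)$. The symbols $\Ex$ and $\Prob$ refer to independent uniform choices from finite sets. For model-theoretic background see \cite{Sim-Book}.

The remainder of the introduction lists the facts we use. In Section 2 we construct invariant measures, assuming only $\NIP$. Section 3 constructs the representations and treats the ordered case, and Section 4 treats the $p$-adic case. In Section 5 we deduce the three theorems and give examples concerning their hypotheses.

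\subsection{Topological dynamics and linear groups}

Let $\Gamma$ be a discrete group. A \emph{$\Gamma$-flow} is a nonempty compact Hausdorff space $Z$ on which $\Gamma$ acts by homeomorphisms. It is \emph{minimal} if all orbits are dense, and \emph{proximal} if every orbit closure in $Z^2$ meets the diagonal.

\begin{fact}\label{fact-boundary}\cite[Chapter III]{Gl-book}
Suppose that $\Gamma$ acts by affine homeomorphisms on a nonempty compact convex subset $Q$ of a locally convex space. Then $Q$ has a minimal proximal subflow.
\end{fact}

\begin{rmk}\label{rmk-finite-sets}
In a minimal proximal flow $Z$, any finite set can be moved into any nonempty open set by an element of $\Gamma$. Indeed, a minimal subflow of $Z^k$ projects to the diagonal on each pair of coordinates, so it is the diagonal of $Z^k$. Hence every orbit closure in $Z^k$ contains the diagonal.
\end{rmk}

\begin{fact}\label{fact-groups}
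Let $\Lambda\leq \GL_N(\mathbb C)$.
\begin{enumerate}
\item (Jordan--Schur) If $\Lambda$ is periodic, it has an abelian normal subgroup whose index is bounded in terms of $N$.
\item (Mal'cev, Selberg) If $\Lambda$ is finitely generated, it is residually finite and virtually torsion-free.
\item (Tits) If $\Lambda$ has no non-abelian free subgroup, it is virtually solvable.
\end{enumerate}
\end{fact}

See \cite{Weh,Tits} for these. We also use two standard facts about ordered groups \cite{BMR}. A group is bi-orderable if its finitely generated subgroups are, and a nontrivial finitely generated bi-orderable group maps onto $\Z$.

\subsection{NIP, VC-dimension and definable amenability}

Since $T$ is $\NIP$, every definable family of sets has finite VC-dimension.

\begin{fact}\label{fact-VC}
Let $\cF$ be a family of subsets of a set $\Omega$, of VC-dimension at most $d\geq 1$. Let $\nu$ be a finitely additive probability measure on an algebra containing $\cF$, and let $0<\eps\leq 1$.
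\begin{enumerate}
\item (Sauer--Shelah) $\cF$ has at most $(k+1)^d$ traces on a set of size $k$.
\item (Vapnik--Chervonenkis) There is $m=m(d,\eps)$ such that for each finite $\cF_0\sq\cF$ there are $x_1,\dots,x_m\in\Omega$ with
\[
\Big|\nu(X)-\frac{|\{l: x_l\in X\}|}{m}\Big|\leq\eps\quad\text{for all } X\in\cF_0.
\]
\item (Haussler \cite{Hau}) If $X_1,\dots,X_k\in\cF$ and $\nu(X_i\sd X_j)\geq\eps$ for $i\neq j$, then $k\leq e(d+1)(2e/\eps)^d$.
\end{enumerate}
\end{fact}

For (1) and (2) see \cite[Chapter 6]{Sim-Book}. No measurability issue arises, because on a finite algebra $\nu$ agrees with a finitely supported measure.

A definable group $G$ is \emph{definably amenable} if it has a left invariant measure. A definable set $X\sq G$ \emph{$G$-divides} if there are $k$ and $(g_i)_{i<\omega}$ in $G$ such that any $k$ of the sets $g_iX$ have empty intersection. The group has $\dfg$ if there is a global type on $G$ whose left translates are all definable over one small model. A subset of $G/G^{00}$ is closed in the \emph{logic topology} if its preimage is type-definable. This makes $G/G^{00}$ a compact group.

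\begin{fact}\label{fact-CS}
Let $G$ be definably amenable.
\begin{enumerate}
\item \cite{CS} Some $q\in S_G(\M)$ is invariant over a small model and has $\Stab(q)=G^{00}$.
\item \cite[Theorem 1.2]{CS} A definable subset of $G$ which does not $G$-divide is weakly generic, and so belongs to a global type with stabilizer $G^{00}$.
\item \cite{PY} If $G$ has $\dfg$, then $G^{00}=G^0$, so $G/G^{00}$ is profinite.
\end{enumerate}
\end{fact}

\section{Proximal flows and invariant measures}

This section produces an invariant measure for any small subgroup of $G$ without non-abelian free subgroups. Most of the argument is purely dynamical.

\begin{definition}
Let $Z$ be a $\Gamma$-flow and $f:Z\rightarrow\R$ continuous. A \emph{test} is a function $z\mapsto \pm f(az)+\theta$, where $a\in\Gamma$ and $\theta\in\R$. Points $z,z'$ are \emph{$\eps$-separated} by a set of tests if $|t(z)-t(z')|\geq\eps$ for some $t$ in that set.

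We say that $f$ has \emph{density at most $d$} if for each $\eps>0$ there is $C(\eps)$ such that, for every $r\geq 1$, any set of points which are pairwise $\eps$-separated by a set of at most $r$ tests has size at most $C(\eps)r^d$.
\end{definition}

It is essential that $d$ does not depend on $\eps$. Note that if $t$ is a test and $h\in\Gamma$, then $z\mapsto t(hz)$ is a test.

Until the end of the proof of Proposition \ref{ping-pong}, $Z$ is a minimal proximal $\Gamma$-flow and $f$ is a non-constant continuous function on $Z$ of density at most $d$.

\begin{lemma}\label{two-sided}
Let $F\sq Z$ be finite and let $V,V'\sq Z$ be nonempty and open. There is $h\in\Gamma$ with $hF\sq V$ and $h^{-1}F\sq V'$.
\end{lemma}
\begin{proof}
By Remark \ref{rmk-finite-sets} and compactness of $Z^{|F|}$, there is a finite $B\sq\Gamma$ such that every subset of $Z$ of size $|F|$ is moved into $V'$ by some element of $B$. Choose $g$ with $gB^{-1}F\sq V$. Then choose $b\in B$ with $bg^{-1}F\sq V'$, and put $h=gb^{-1}$.
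\end{proof}

\begin{lemma}\label{alternation}
For all reals $\alpha<\beta$ there is $L$ with the following property. Every infinite sequence of tests has an infinite subsequence $(u_j)_{j\geq1}$ for which there are no $z\in Z$ and $j_1<\dots<j_{2L}$ satisfying
\begin{equation}\label{eq-alt}
u_{j_{2l-1}}(z)\leq\alpha\quad\text{and}\quad u_{j_{2l}}(z)\geq\beta\qquad(1\leq l\leq L).
\end{equation}
\end{lemma}
\begin{proof}
Take $L$ with $2^L>C(\beta-\alpha)L^d$. By Ramsey's theorem there is a subsequence in which (\ref{eq-alt}) has a solution either for no increasing tuple of indices or for all of them. Suppose the latter. Given $S\sq\{1,\dots,L\}$, let $(j_{2l-1},j_{2l})$ be $(3l-1,3l)$ if $l\in S$, and $(3l,3l+1)$ otherwise. A solution $z_S$ has $u_{3l}(z_S)\geq\beta$ for $l\in S$ and $u_{3l}(z_S)\leq\alpha$ for $l\notin S$. So $2^L$ points are pairwise $(\beta-\alpha)$-separated by $L$ tests, a contradiction.
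\end{proof}

\begin{definition}
Let $s,L\geq1$ and $\eta>0$. An \emph{$(s,L,\eta)$-system} is a finite nonempty family $(S_i)_{i\in I}$ of sets of tests, each of size at most $s$, such that:
\begin{enumerate}[(a)]
\item for each $i$ there is $z_i\in Z$ with $t(z_i)\geq3\eta$ for all $t\in S_i$;
\item for each $z\in Z$ there are at most $L$ indices $i$ such that $t(z)>0$ for all $t\in S_i$.
\end{enumerate}
Its \emph{size} is $|I|$ and its \emph{length} is $|\bigcup_iS_i|$. We put
\begin{align*}
W_i&=\{z: t(z)>\eta\text{ for all }t\in S_i\},\\
V_i&=\{z: t(z)>2\eta\text{ for all }t\in S_i\}.
\end{align*}
For $\delta>0$, the system is \emph{$\delta$-splittable} if there is a test $t$ with the following property. For every finite $F\sq Z$ there is $h\in\Gamma$ such that $t>2\eta$ on $hF$, while for at least $\delta|I|$ indices $i$ some $z\in W_i$ has $t(hz)\leq\eta$.
\end{definition}

\begin{lemma}\label{system-bound}
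An $(s,L,\eta)$-system of length at most $r$, where $r\geq1$, has size at most $LC(\eta)r^d$.
\end{lemma}
\begin{proof}
Choose a maximal $J\sq I$ such that the points $z_j$, for $j\in J$, are pairwise $\eta$-separated by the tests of the system. Then $|J|\leq C(\eta)r^d$. For each $i\in I$ there is $j\in J$ with $|t(z_i)-t(z_j)|<\eta$ for all these tests, so that $t(z_j)>0$ for all $t\in S_i$. By (b), each $j$ serves at most $L$ indices $i$.
\end{proof}

\begin{lemma}\label{splitting}
Given $s,L,\eta$, there is $L'$ with the following property. If an $(s,L,\eta)$-system of size $n$ and length at most $r$, where $r\geq1$, is $\delta$-splittable, then there is an $(s+2,L',\eta/9)$-system of size at least $\delta nr$ and length at most $3r$.
\end{lemma}
\begin{proof}
Let $t$ witness splittability. We recursively choose $h_j\in\Gamma$, sets $I_j\sq I$ with $|I_j|\geq\delta n$, and points $\xi_{i,j}\in W_i$ for $i\in I_j$. At stage $j$ we apply the definition to the finite set of points chosen before. Writing $u_j(z)=t(h_jz)$, we obtain
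\begin{equation}\label{eq-triangular}
u_j(\xi_{i,j})\leq\eta\quad\text{and}\quad u_{j'}(\xi_{i,j})>2\eta\ \text{ for } j'>j.
\end{equation}
This persists in subsequences. So we may assume that all $I_j$ equal one set $I'$, and that $(u_j)$ satisfies the conclusion of Lemma \ref{alternation} for $\alpha=4\eta/3$ and $\beta=5\eta/3$. Let $L_1$ be the constant from that lemma.

For $i\in I'$ and $1\leq j\leq r$, put
\[
S_{i,j}=S_i\cup\{\alpha-u_j,\ u_{j+1}-\beta\}.
\]
By (\ref{eq-triangular}), every test in $S_{i,j}$ is at least $\eta/3$ at $\xi_{i,j}$. This gives (a).

For (b), fix $z$ and suppose that all tests in $S_{i,j}$ are positive at $z$. There are at most $L$ possibilities for $i$. Also $u_j(z)<\alpha$ and $u_{j+1}(z)>\beta$. Two indices $j$ with this property cannot be consecutive, so $L_1$ of them would give a solution of (\ref{eq-alt}). Thus $L'=LL_1$ works. The bounds on size and length are immediate.
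\end{proof}

\begin{prop}\label{ping-pong}
$\Gamma$ has a non-abelian free subgroup.
\end{prop}
\begin{proof}
Call an integer $k\geq 0$ \emph{attained} if there are $s,L,\eta$ and $c>0$ such that, for infinitely many $r$, some $(s,L,\eta)$-system has length at most $r$ and size at least $cr^k$. By Lemma \ref{system-bound}, every attained $k$ is at most $d$.

Since $f$ is not constant, there are $\eta>0$ and a test $t$ which takes a value greater than $2\eta$ and a value at most $\eta$. Consider the $(1,1,\eta)$-system consisting of one empty set of tests, for which $W_i=Z$. By Remark \ref{rmk-finite-sets}, and because each $h\in\Gamma$ is surjective, $t$ shows that this system is $1$-splittable. So $1$ is attained, by Lemma \ref{splitting}.

Let $k\geq1$ be the largest attained integer, witnessed by $s,L,\eta,c$. Put $\delta=1/(200s)$. If the witnessing systems were $\delta$-splittable for infinitely many $r$, then $k+1$ would be attained by Lemma \ref{splitting}. We can therefore fix an $(s,L,\eta)$-system $(S_i)_{i\in I}$ of size $n\geq200L$ which is not $\delta$-splittable.

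For each test $t$ of this system there is a finite $F_t\sq Z$ with the following property: whenever $t>2\eta$ on $hF_t$, we have $t>\eta$ on $hW_l$ for all but at most $\delta n$ indices $l$. Let $F=\bigcup_tF_t$. The sets $V_i$ are nonempty and open, so Lemma \ref{two-sided} gives $h_{ij}\in\Gamma$ with $h_{ij}F\sq V_i$ and $h_{ij}^{-1}F\sq V_j$. For fixed $i,j$, each of the inclusions
\[
h_{ij}W_l\sq W_i,\qquad h_{ij}^{-1}W_l\sq W_j
\]
then fails for at most $s\delta n=n/200$ indices $l$.

Choose nine indices $i_0$ and $i(a,\sigma)$, for $a\in\{1,2,3,4\}$ and $\sigma=\pm1$, independently and uniformly from $I$. Put $g_a=h_{i(a,1)\,i(a,-1)}$ and $W(a,\sigma)=W_{i(a,\sigma)}$. For all $a,\sigma$, all $b\neq a$ and $\tau=\pm1$, consider the conditions
\[
g_a^{\sigma}W_{i_0}\sq W(a,\sigma),\qquad g_a^\sigma W(b,\tau)\sq W(a,\sigma),\qquad z_{i_0}\notin W(a,\sigma).
\]
There are $8+48+8=64$ of them, and each fails with probability at most $1/200$. For the last kind this follows from (b) and $n\geq 200L$. Fix a choice for which all of them hold.

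A nonempty product $g_{a_1}^{\sigma_1}\cdots g_{a_m}^{\sigma_m}$ in which consecutive indices $a_j$ are distinct sends $z_{i_0}$ into $W(a_1,\sigma_1)$. Hence it is not the identity. Every nontrivial reduced word in $g_1g_2$ and $g_3g_4$ is such a product, so these two elements freely generate a free group.
\end{proof}

We now return to definable groups. To get a density bound which does not depend on the precision, we use two-sided translates of a definable set.

\begin{prop}\label{invariant-measure}
Let $G$ be definable in an $\NIP$ theory, and let $\Gamma\leq G$ be small and have no non-abelian free subgroup. Then there is a $\Gamma$-invariant measure on $G$ which vanishes on every definable set disjoint from $\Gamma$.
\end{prop}
\begin{proof}
Let $Q$ be the set of measures on $G$ which vanish on all definable sets disjoint from $\Gamma$, with the topology of pointwise convergence. It is nonempty, compact, convex and $\Gamma$-invariant. By Fact \ref{fact-boundary} it has a minimal proximal subflow $Z$. It suffices to show that $Z$ is a point.

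Otherwise there is a definable $D\sq G$ such that $f(\nu)=\nu(D)$ is not constant on $Z$. Let $d\geq 1$ bound the VC-dimension of the family $\{gD:g\in G\}$, and that of the family of sets
\[
D_g=\{(u,x)\in G^2: ugx\in D\}\qquad(g\in G).
\]
We show that $f$ has density at most $d$, contradicting Proposition \ref{ping-pong}.

Let $A\sq\Gamma$ be finite and nonempty, and let $0<\eps\leq 1$. Suppose that $\nu_1,\dots,\nu_k\in Z$ are pairwise $\eps$-separated by the tests $\nu\mapsto f(a\nu)$, for $a\in A$. Fix $\nu_0\in Z$. By minimality there are $\gamma_i\in\Gamma$ with
\[
|f(a\gamma_i\nu_0)-f(a\nu_i)|<\eps/5\qquad(a\in A).
\]
Here $f(a\gamma_i\nu_0)=\nu_0((a\gamma_i)^{-1}D)$. By Fact \ref{fact-VC}(2), with $m=m(d,\eps/5)$, there are $x_1,\dots,x_m\in G$ such that
\[
\Big|f(a\nu_i)-\frac{|\{l:a\gamma_ix_l\in D\}|}{m}\Big|<2\eps/5\qquad(a\in A,\ i\leq k).
\]
So the sets $D_{\gamma_i}$ have distinct traces on $A\times\{x_1,\dots,x_m\}$. Fact \ref{fact-VC}(1) gives $k\leq(m+1)^d|A|^d$.
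\end{proof}

\section{Unitary representations and the ordered case}

In this section and the next, $G$ is a definable group, $\Gamma\leq G$ is any subgroup, and $\mu$ is a $\Gamma$-invariant measure on $G$. Let $\pi$ be the unitary representation of $\Gamma$ on $L^2(\mu)=L^2(S_G(\M),\mu)$. For definable $X,Y\sq G$ we have $\pi(\gamma)\one_X=\one_{\gamma X}$ and $\|\one_X-\one_Y\|^2=\mu(X\sd Y)$.

\begin{lemma}\label{approximation}
For every $d\geq 1$ and $0<\eps\leq 1$ there is $N(d,\eps)$, independent of $G$, $\Gamma$ and $\mu$, with the following property. Let $\cF$ be a nonempty family of definable subsets of $G$, closed under left translation by $\Gamma$ and of VC-dimension at most $d$. Then there is a $\Gamma$-invariant subspace $\cH\sq L^2(\mu)$ of dimension at most $N(d,\eps)$ such that every $\one_X$, for $X\in\cF$, is within distance $\eps$ of $\cH$.
\end{lemma}
\begin{proof}
Put $r=\eps/2$, and let $\cK$ be the closure of $\{\one_X:X\in\cF\}$. By Fact \ref{fact-VC}(3), $\cK$ is compact, and there are $u_1,\dots,u_P\in\cK$ with $P\leq e(d+1)(2e/r^2)^d$ such that every point of $\cK$ is within distance $r$ of some $u_i$.

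The isometry group of $\cK$ is compact. Average the uniform measure on $\{u_1,\dots,u_P\}$ over its Haar measure. This gives an isometry-invariant probability measure $\lambda$ on $\cK$. Every closed ball of radius $r$ centred in $\cK$ meets each isometric image of $\{u_1,\dots,u_P\}$, so it has $\lambda$-measure at least $1/P$.

The operator
\[
Aw=\int_\cK\langle w,u\rangle u\,d\lambda(u)
\]
is positive, has trace at most $1$, and commutes with $\pi(\Gamma)$. Let $\cH$ be the sum of its eigenspaces for eigenvalues greater than $r^2/P$. Then $\cH$ is invariant and $\dim\cH\leq P/r^2$.

Let $v\in\cK$, and let $w$ be its component orthogonal to $\cH$. Suppose $\|w\|>r$. If $\|u-v\|\leq r$, then $|\langle w,u\rangle|\geq\|w\|(\|w\|-r)$. Therefore
\[
\frac{r^2}{P}\|w\|^2\geq\langle Aw,w\rangle=\int_\cK|\langle w,u\rangle|^2\,d\lambda(u)\geq\frac1P\|w\|^2(\|w\|-r)^2.
\]
It follows that $\|w\|\leq2r=\eps$.
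\end{proof}

\begin{lemma}\label{kernel-estimate}
Let $\cF,\eps,\cH$ be as in Lemma \ref{approximation}, and let $\Theta\leq\Gamma$ be a finite subgroup which acts trivially on $\cH$.
\begin{enumerate}
\item $\mu(X\sd hX)\leq4\eps^2$ for all $X\in\cF$ and $h\in\Theta$.
\item If $R$ is a convex combination of indicators of members of $\cF$, then $\|R-\Ex_{h\in\Theta}\pi(h)R\|\leq\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\one_X$ is within $\eps$ of a vector fixed by $\pi(h)$. So $\|\one_X-\one_{hX}\|\leq2\eps$, which is (1). For (2), $R$ is within $\eps$ of $\cH$ by convexity, and $\Ex_{h\in\Theta}\pi(h)$ is the orthogonal projection onto a subspace containing $\cH$.
\end{proof}

Now assume (O). The lexicographic order restricts to a definable linear order $<$ on $G$. It need not be related to the group operation in any way.

\begin{prop}\label{ordered}
Let $d\geq 1$ bound the VC-dimension of the family $\cF$ of sets
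\[
E(a,b)=\{x\in G:ax<bx\}\qquad(a,b\in G).
\]
Then $\pi$ has a subrepresentation of dimension at most $N(d,1/4)$ whose kernel is torsion-free.
\end{prop}
\begin{proof}
Since $\gamma E(a,b)=E(a\gamma^{-1},b\gamma^{-1})$, Lemma \ref{approximation} applies to $\cF$. Let $\cH$ be the subspace it gives for $\eps=1/4$. Suppose that a subgroup $\Theta\leq\Gamma$ of finite order $m\geq2$ acts trivially on $\cH$. Put
\[
R=\frac1{m-1}\sum_{a\in\Theta\setminus\{1\}}\one_{E(a,1)}.
\]
Then $(m-1)R(x)$ is the number of elements of $\Theta x$ below $x$. So on each coset $\Theta x$, the function $R$ takes each of the values $0,\frac1{m-1},\dots,1$ exactly once. For every $x\in G$ we therefore have
\[
\Ex_{h\in\Theta}R(hx)=\frac12,\qquad \Ex_{h\in\Theta}\Big(R(hx)-\frac12\Big)^2=\frac{m+1}{12(m-1)}>\frac1{12}.
\]
As $\mu$ is $\Theta$-invariant, $\|R-\frac12\|^2>\frac1{12}$. But Lemma \ref{kernel-estimate}(2) gives $\|R-\frac12\|^2\leq\frac1{16}$.
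\end{proof}

In the ordered case we can also say more about stabilizers.

\begin{lemma}\label{bi-order}
Assume (O). If $q\in S_G(\M)$ is invariant over a small model, then $\Stab(q)$ is bi-orderable.
\end{lemma}
\begin{proof}
It suffices to order a finitely generated subgroup $\Lambda\leq\Stab(q)$. Let $M$ be a small model containing $\Lambda$, over which $G$ is defined and $q$ is invariant. Choose $y$ with $y^{-1}\models q|M$, and then $x\models q|My$. For $a,b\in\Lambda$, put $a\prec b$ if $yax<ybx$. This is a linear order.

Let $\gamma\in\Lambda$. Since $\gamma x\models q|My$, we have $(y,\gamma x)\equiv_M(y,x)$. So $\prec$ is right invariant. Next, $(y\gamma)^{-1}\models q|M$, so $y\gamma\equiv_My$. Also $x$ realizes $q$ over $M\cup\{y\gamma\}$. By $M$-invariance of $q$ we get $(y\gamma,x)\equiv_M(y,x)$. So $\prec$ is left invariant.
\end{proof}

\section{The $p$-adic case}

Assume (P), and let $G\sq\M^n$. For $y\in\M^n$, let $v(y)$ be the minimum of the valuations of its coordinates, with $v(0)=\infty$. In an expression such as $v(ax-bx)$, products are taken in $G$ and the difference is taken in $\M^n$. Put
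\[
B=p^n,\qquad c=\frac1{8B}.
\]
For $\gamma\neq\infty$, each class of the equivalence relation $v(y-y')\geq\gamma$ splits into at most $B$ classes of the relation $v(y-y')>\gamma$.

We handle elements of small prime order by definable choice, and those of large prime order by the valuation.

\begin{lemma}\label{choice}
For each $\ell\geq 1$ there is a definable function $\ch_\ell$ which selects an element from each $\ell$-element subset of $\M^n$.
\end{lemma}
\begin{proof}
The set $\{y_1,\dots,y_\ell\}$ is coded by the coefficients of the polynomial $\prod_i(X_0+\sum_jy_{ij}X_j)$. The theory of the field $\Q_p$ has definable Skolem functions \cite{vdD}, so an element of the set can be chosen definably from its code.
\end{proof}

The next lemma says that a valuation with bounded branching cannot be almost invariant under a group of large prime order.

\begin{lemma}\label{large-primes}
Let $\Theta$ be a group of prime order $\ell>1/c$, and let $(y_a)_{a\in\Theta}$ be distinct points of $\M^n$. Define
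\[
\phi(a,b)=\Prob_{a',b'\in\Theta}\big(v(y_a-y_b)>v(y_{a'}-y_{b'})\big).
\]
Then $\Ex_{a,b,h\in\Theta}|\phi(ah,bh)-\phi(a,b)|>c^2/10$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the random variable $v(y_a-y_b)$. For $\gamma\neq\infty$, the bound on branching and the Cauchy--Schwarz inequality give $\Prob(\Delta>\gamma)\geq\Prob(\Delta\geq\gamma)/B$. Hence $\Prob(\Delta=\gamma)\leq1-1/B$. The same bound holds for $\Prob(\Delta=\infty)=1/\ell$. So two independent copies of $\Delta$ differ with probability at least $1/B$, and
\[
\Ex\,\phi\geq\frac1{2B}=4c.
\]

Write $a\sim_\theta b$ for $\phi(a,b)>\theta$, and put $w_\theta(t)=\Prob_{a}(a\sim_\theta at)$. For fixed $t$, the pairs $(a,at)$ and $(ah,aht)$ are independent. Since $\Theta$ is abelian, it follows that
\[
\Ex_{a,b,h}|\phi(ah,bh)-\phi(a,b)|=\int_0^12\,\Ex_t\big[w_\theta(t)(1-w_\theta(t))\big]\,d\theta.
\]
Suppose that this is at most $c^2/10$. Then we can fix $\theta\in[c,2c]$ such that $w=w_\theta$ satisfies
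\begin{equation}\label{eq-nearly-boolean}
\Ex\,[w(1-w)]\leq c/20.
\end{equation}

Let $\omega=\Ex\,w=\Prob(\phi>\theta)$. Then $\omega\geq\Ex\,\phi-\theta\geq2c$. As $\phi$ is a non-decreasing function of $\Delta$, there is a value $\gamma$ taken by $\Delta$ such that $a\sim_\theta b$ if and only if $v(y_a-y_b)\geq\gamma$. Thus $\sim_\theta$ is an equivalence relation. Moreover $\Prob(\Delta<\gamma)>\theta$, so $\omega<1-c$.

Transitivity of $\sim_\theta$ gives
\[
1-w(tt')\leq(1-w(t))+(1-w(t')).
\]
So the sets $S=\{t:w(t)\geq3/4\}$ and $S'=\{t:w(t)\geq1/2\}$ satisfy $SS\sq S'$. Pointwise we have $|\one_S-w|\leq4w(1-w)$ and $|\one_{S'}-w|\leq2w(1-w)$. By (\ref{eq-nearly-boolean}),
\[
\frac{|S|}\ell\geq\omega-\frac c5>0,\qquad \frac{|S'|}\ell\leq\omega+\frac c{10}<1.
\]
The Cauchy--Davenport theorem states that $|SS|\geq\min(\ell,2|S|-1)$. Hence $|S'|\geq2|S|-1$. This gives $1/\ell\geq\omega-c/2>c$, a contradiction.
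\end{proof}

\begin{prop}\label{p-adic}
The representation $\pi$ has a subrepresentation with torsion-free kernel, whose dimension is bounded in terms of $T$ and the formulas defining $G$.
\end{prop}
\begin{proof}
Let $\cF$ consist of the sets
\[
\{x\in G:v(ax-bx)>v(a'x-b'x)\}\qquad(a,b,a',b'\in G),
\]
together with the sets
\[
Y(a_1,\dots,a_\ell)=\{x\in G:a_1x=\ch_\ell(\{a_1x,\dots,a_\ell x\})\},
\]
where $\ell\leq1/c$ is prime and $a_1,\dots,a_\ell\in G$ are distinct. This is a finite union of definable families, and it is closed under left translation. Its VC-dimension is bounded independently of the parameters defining $G$. Let $\cH$ be given by Lemma \ref{approximation} with $\eps=c/7$. Suppose that a subgroup $\Theta\leq\Gamma$ of prime order $\ell$ acts trivially on $\cH$.

If $\ell\leq1/c$, list $\Theta$ as $a_1=1,a_2,\dots,a_\ell$. The set $Y=Y(a_1,\dots,a_\ell)$ meets each coset $\Theta x$ exactly once. So $\mu(Y)=1/\ell$ and $\Ex_{h\in\Theta}\pi(h)\one_Y=1/\ell$. Then
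\[
\|\one_Y-1/\ell\|=\sqrt{\ell-1}/\ell\geq c>\eps,
\]
contradicting Lemma \ref{kernel-estimate}(2).

If $\ell>1/c$, let $\phi_x$ be the function of Lemma \ref{large-primes} for the points $y_a=ax$, where $x\in G$. Then $\phi_x(ah,bh)=\phi_{hx}(a,b)$ for $a,b,h\in\Theta$. For fixed $a,b$, the function $x\mapsto\phi_x(a,b)$ is an average of indicators of members of $\cF$. By Lemma \ref{kernel-estimate}(1),
\[
\int\Ex_{a,b,h}|\phi_x(ah,bh)-\phi_x(a,b)|\,d\mu(x)\leq4\eps^2<c^2/10.
\]
The integrand is constant on the pieces of a finite definable partition of $G$. By Lemma \ref{large-primes} it exceeds $c^2/10$ everywhere, a contradiction.
\end{proof}

\section{Periodic subgroups and examples}

Let $N$ be the bound from Proposition \ref{ordered} or Proposition \ref{p-adic}, according to the case. It does not depend on $\Gamma$, on $\mu$, or on the parameters defining $G$.

\begin{proof}[Proof of Theorem \ref{main-alt}]
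After enlarging the monster model we may assume that $\Gamma$ is small. Let $\mu$ be the measure from Proposition \ref{invariant-measure}.

(1) Propositions \ref{ordered} and \ref{p-adic} give $\rho:\Gamma\rightarrow\U(N)$ with torsion-free kernel. Free subgroups lift, so $\rho(\Gamma)$ has no non-abelian free subgroup. By Fact \ref{fact-groups}(3) it is virtually solvable. The identity component of its closure is then a solvable compact connected Lie group, hence a torus. So $\rho(\Gamma)$ is virtually abelian.

(2) Let $\Gamma_0=\ker\pi$. Apply Lemma \ref{approximation} to the translates of each definable subset of $G$, with arbitrarily small $\eps$. This shows that the finite-dimensional subrepresentations of $\pi$ span a dense subspace. By Fact \ref{fact-groups}(2), $\Gamma/\Gamma_0$ is residually finite. If it is infinite, we are done.

Otherwise $\Gamma_0$ is infinite and finitely generated. Take $q$ in the support of $\mu$. It is finitely satisfiable in $\Gamma$, so it is invariant over a small model. For $\gamma\in\Gamma_0$ and definable $X$ we have $\mu(X\sd\gamma X)=0$, so $X\sd\gamma X\notin q$. Thus $\Gamma_0\leq\Stab(q)$. By Lemma \ref{bi-order}, $\Gamma_0$ is bi-orderable, and so it maps onto $\Z$. Hence $\Gamma$ has subgroups of arbitrarily large finite index. Their normal cores give the required quotients.
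\end{proof}

\begin{proof}[Proof of Theorem \ref{main-JS}]
A periodic group $\Gamma$ has no nontrivial torsion-free subgroup. So Theorem \ref{main-alt}(1) applies to it, and the resulting homomorphism to $\U(N)$ is injective. By Fact \ref{fact-groups}(1), $\Gamma$ has an abelian normal subgroup $A$ of bounded index. Simultaneous diagonalization embeds $A$ in $(\Q/\Z)^N$. This proves (1).

If $\Gamma$ is finitely generated or has finite exponent, then the same holds for $A$. Hence $A$ is finite, which proves (2). For (3), an infinite subgroup of $G$ either has an element of infinite order or is virtually abelian by (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-decomp}]
(1) Take $\Gamma=G$ and a left invariant measure $\mu$. We claim that $\pi$ factors through a strongly continuous representation of $G/G^{00}$.

Fix a definable $X\sq G$ and $\delta>0$. For $k\geq1$, choose $m_k>k/\delta$, and let $\psi_k(g)$ be the formula saying that there are $g_1,\dots,g_{m_k}\in G$ such that no point lies in $k$ of the sets $g_i(X\sd gX)$. By invariance of $\mu$, $\psi_k(g)$ implies $\mu(X\sd gX)<\delta$.

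If $g\in G^{00}$, then $X\sd gX$ belongs to no $G^{00}$-invariant global type. By Fact \ref{fact-CS}(2) it $G$-divides, so $g$ satisfies some $\psi_k$. By saturation, finitely many $\psi_k$ cover $G^{00}$. We obtain a definable $Y\supseteq G^{00}$ with $\|\pi(g)\one_X-\one_X\|^2<\delta$ for all $g\in Y$. The cosets of $G^{00}$ contained in $Y$ form an open neighbourhood of the identity in $G/G^{00}$. Since $\delta$ is arbitrary and the functions $\one_X$ span a dense subspace, the claim follows.

Let $\rho$ be the subrepresentation from Proposition \ref{ordered} or \ref{p-adic}, and put $H=\ker\rho$. Then $H$ is torsion-free. By the claim it contains $G^{00}$ and is type-definable. The induced map $G/H\rightarrow\U(N)$ is a continuous injection of a compact group, so it is an isomorphism onto a closed subgroup.

(2) By Fact \ref{fact-CS}(3), $G/H$ is profinite. It is also a Lie group, so it is finite. A type-definable subgroup of finite index has type-definable complement, so $H$ is definable.

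(3) Apply Lemma \ref{bi-order} to the type from Fact \ref{fact-CS}(1).
\end{proof}

\begin{coro}
Let $G$ and $N$ be as in Theorem \ref{main-JS}.
\begin{enumerate}
\item If $G$ is infinite, then $G(\M)$ has an element of infinite order.
\item If $A\leq G$ is abelian, then $|\{a\in A:a^m=1\}|\leq m^N$ for all $m\geq1$.
\item (Selberg's lemma) If $G$ is definably amenable, then every finitely generated subgroup of $G$ is virtually torsion-free.
\end{enumerate}
\end{coro}
\begin{proof}
By saturation, if $G(\M)$ is periodic then it has finite exponent, and so it is finite. This gives (1). The group in (2) embeds in the diagonal subgroup of $\U(N)$. For (3), combine Theorem \ref{main-decomp}(1) with Fact \ref{fact-groups}(2).
\end{proof}

\begin{rmk}
The proof of Proposition \ref{ordered} also applies to a single finite group $\Gamma$, with its uniform measure and any linear order. If the sets $\{x:ax<bx\}$ have VC-dimension at most $d\geq 1$, then $\Gamma$ has a faithful complex representation of dimension at most $64e(d+1)(128e)^d$. A faithful complex representation of $\mathbb F_p^k$ has dimension at least $k$. So for every linear order on $\mathbb F_p^k$ this VC-dimension is $\Omega(\log k)$, uniformly in $p$. This is a quantitative form of the theorem of Shelah and Simon.
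\end{rmk}

The following examples show the limits of the theorems.

\begin{itemize}
\item Neither $\NIP$ nor an order suffices alone in Theorem \ref{main-JS}. An infinite $\mathbb F_2$-vector space is stable, and one is definable in $(\N,+,\times,<)$.

\item The theorem fails for interpretable groups. Let $A=\bigoplus_{i<\omega}\Z$, ordered lexicographically. Ordered abelian groups are $\NIP$ \cite{GS}, and $A/2A$ is infinite of exponent $2$.

\item In Theorem \ref{main-decomp}(1), $H$ cannot in general be definable. Such an $H$ would have finite index. But $\SO_2$ over a real closed field is divisible and has torsion.

\item Definable amenability cannot be dropped from Theorem \ref{main-decomp}(1). The group $\PSL_2(\R)$ is simple and has torsion, so a homomorphism to $\U(N)$ with torsion-free kernel would be injective. However, a nontrivial unipotent element has infinite order and is conjugate to its square, while a unitary matrix conjugate to its square has finite order.
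\end{itemize}

Proposition \ref{invariant-measure} and Lemma \ref{approximation} hold in every $\NIP$ theory. What we lack in a general distal theory is a substitute for the order or the valuation. We expect the following weaker conclusion there, but we have not been able to prove it.

\begin{Conj}
Every group of finite exponent interpretable in a distal theory is locally finite.
\end{Conj}

\end{document}
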